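\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\real}{\mathbb{R}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\as}{\mathrm{as}}
\newcommand{\dGa}{\mathrm{d}\Gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\re}{\mathrm{Re}\,}
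\newcommand{\slim}{\operatorname*{s-lim}}

\title{Asymptotic completeness and inclusive collision cross-sections in the massless Nelson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove asymptotic completeness of Compton scattering in the translationally invariant massless Nelson model, without any infrared regularization. The result holds at arbitrary coupling near the bottom of the spectrum, and at weak coupling up to any energy below the Cherenkov threshold. In particular, the asymptotic velocity of the electron exists on all states in this range, and the operators proposed by Dybalski to describe inclusive collision processes are orthogonal projections, as he conjectured.
\end{abstract}

\section{Introduction}

A charged particle which changes its velocity emits infinitely many soft photons \cite{BN37}. One response to this fact is to sum over the unobserved photons, which leads to inclusive cross-sections \cite{YFS61} and, in algebraic quantum field theory, to the particle detectors of \cite{BPS91}. Another is to dress the particle with a coherent photon cloud. This has been done rigorously in non-relativistic models \cite{Fr73,Pi03,Pi05,CFP10,BDG21}. Both approaches lead to the question of how an \emph{arbitrary} state behaves at large times. Here we answer it for the low-energy states of the Nelson model.

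The model is defined on $\hil=L^2(\real^3)\otimes\F$, where $\F=\Gamma(L^2(\real^3))$, by
\begin{equation}\label{H}
H=\tfrac12p^2+\dGa(|k|)+\phi(G_x),\qquad P=p+\dGa(k).
\end{equation}
Here $(x,p)$ are the position and momentum of the electron, whose mass is scaled to one, and
\[
\phi(h)=a^*(h)+a(h),\qquad G_x(k)=\ka(k)\e^{-ikx},\qquad \ka(k)=\la\hat\rho(k)/\sqrt{2|k|},
\]
with a real-valued $\hat\rho\in C_0^\infty(\real^3)$. We impose no condition on $\hat\rho(0)$, so the infrared-singular case $\hat\rho(0)\neq0$ is included. Let $\xi\mapsto E(\xi)$ be the lower boundary of the joint spectrum of $(H,P)$, and let $E_0=\inf\si(H)$.

Dybalski \cite{Dy12} proposed to detect the electron and the photons by the limits $C^+(f)$ and $C^+_g(\chi)$, as $t\to\infty$, of
\begin{equation}\label{detectors}
\e^{itH}f(x/t)\e^{-itH},\qquad \e^{itH}\dGa\big(g(k)\chi(y/t)g(k)\big)\e^{-itH},
\end{equation}
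where $y$ is the photon position. From these he formed coincidence operators $Q^\pm$, which select a configuration of hard particles accompanied by unspecified soft photons. His main theorem says that $Q^\pm$ are orthogonal projections on the scattering states of a model without the infrared problem. He conjectured that this persists in the infrared-singular case, and identified the existence of $C^+(f)$ as the obstacle.

To our knowledge, in the infrared-singular case $C^+(f)$ has so far been controlled only on scattering states of the kind constructed at weak coupling in \cite{Pi05}, and their completeness has remained open. Fr\"ohlich, Griesemer and Schlein \cite{FGS04} proved completeness at weak coupling with an infrared cut-off. For massless photons without such a cut-off, completeness is known for the weakly coupled, infrared-regular spin-boson model \cite{DGK15,FS14}. For atoms it has been reduced to a hypothesis on the photon number \cite{Ge02,FS14,GK26}. At arbitrary coupling, dressed ground states at fixed momentum were obtained in \cite{HHS23}.

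To state our result, let $W(h)=\e^{i\phi(h)}$. For $h\in L^2(\real^3)$ vanishing near zero we set
\[
W_+(h)=\slim_{t\to\infty}\e^{itH}W(\e^{-it|k|}h)\e^{-itH},
\]
and we denote the corresponding annihilation operators by $a_+$.

\begin{theorem}\label{main}
Let $\Sigma=E_0+s$. Assertions (a)--(c) below hold
\begin{enumerate}
\item[(i)] for every $\la\in\real$, if $s>0$ is sufficiently small;
\item[(ii)] for every $0<s<1/2$, if $|\la|$ is sufficiently small.
\end{enumerate}
\begin{enumerate}
\item[(a)] The operators $W_+(h)$ exist on $\one(H<\Sigma)\hil$ and on the closed span $\hil^+$ of the vectors $W_+(h)\Psi$, $\Psi\in\one(H<\Sigma)\hil$. On $S_\Sigma=\{\xi\,|\,E(\xi)<\Sigma\}$ the function $E$ is $C^1$ and $|\nabla E|<1$. There is a unitary $U_+:\hil^+\to L^2(S_\Sigma,d\xi)\otimes\F$ under which
\begin{gather*}
a_+(k)=a(k)+\gamma_\xi(k),\qquad \gamma_\xi(k):=\frac{\ka(k)}{|k|-k\cdot\nabla E(\xi)},\\
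H=E(\xi)+\int dk\,|k|\,a_+^*(k)a_+(k),\qquad P=\xi+\int dk\,k\,a_+^*(k)a_+(k).
\end{gather*}
\item[(b)] For $f\in C_0^\infty(\real^3)$ the strong limit $C^+(f)$ exists on all of $\hil^+$ and equals $f(\nabla E(\xi))$.
\item[(c)] The operator $Q^+$ exists and is an orthogonal projection on $\hil^+$ (see Theorem~\ref{projections}).
\end{enumerate}
The same is true for $t\to-\infty$.
\end{theorem}

Thus every state of energy below $\Sigma$ decays into one electron on the mass shell, the Bloch--Nordsieck cloud of its final velocity, and a Fock state of further photons. The energy $1/2$ in (ii) is that of a free electron moving at the speed of light. Some restriction on $s$ or $\la$ is necessary even below this energy (Proposition~\ref{example}).

The main step is to show that the energy which has not been radiated by time $T$ is $O(T^{-0.999})$. We remove from the state the photons which have already left, which does not affect the future of the electron. We then show that a fixed fraction of the remaining energy escapes before time $cT$, with $c$ close to one, and we iterate. No bound on the photon number is assumed. The argument uses the translation representation of Lax and Phillips \cite{LP67} (cf.\ \cite{JP96}), the Fock space partition of Derezi\'nski and G\'erard \cite{DG99}, and a variant of Pizzo's induction over infrared scales \cite{Pi03}. The iteration is in the spirit of Morawetz's proof of local energy decay.

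Section~\ref{Prelim} collects the basic estimates, and Section~\ref{Relax} proves the energy decay. The detectors are treated in Section~\ref{Detect}, completeness in Section~\ref{Complete}, and the operators $Q^\pm$ in Section~\ref{Cross}. Section~\ref{Outlook} describes what remains open. The more technical proofs are in the Appendices.

\section{Preliminaries}\label{Prelim}

It is useful to work in a frame moving with velocity $v$, $|v|<1$. Up to a constant, $\e^{-ivx}(H-v\cdot P)\e^{ivx}$ is the operator \eqref{H} with $\dGa(|k|)$ replaced by
\[
H_\ph=\dGa(\om),\qquad \om(k)=|k|-v\cdot k\ge c_0|k|,\qquad c_0:=1-|v|.
\]
From now on $H$ denotes this operator, normalized so that $\inf\si(H)=0$. The change of frame shifts $P$ by $v$ and $x(t):=\e^{itH}x\e^{-itH}$ by $vt$, and it does not affect $W_+$ or the cloud. Let $H(\xi)$ be the fibers of $H$ at total momentum $\xi$. In a fiber $p=\xi-\dGa(k)$, and the annihilation operator is $\e^{ikx}a(k)$. We write $\ev{A}_\Psi=(\Psi,A\Psi)$ and
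\[
K=H-E(P),\qquad d(\xi)=\sqrt{2E(\xi)},\qquad \one_b=\one(H<b^2/2),\qquad \hil_b=\one_b\hil .
\]

Constants denoted by $C$ depend only on $\hat\rho$, an upper bound on $|\la|$ and a lower bound on $c_0$. We will choose parameters $\si_0$, $\Lambda$ and, last of all, a small $b$. Constants $C_*$ and $C_N$ may depend on these as well. Our estimates also apply on $\hil\otimes\F$, with operators acting on the first factor. We use the standard fact that $H_\ph^n(H+1)^{-n}$ is bounded for $n=1,2$ (see \cite[Lemma 2.2]{Dy12}).

An operator has \emph{range} $r$ if it enlarges supports in $x$ by at most $r$.

\begin{lemma}\label{velocity}
(a) $\pm q\cdot p\le H(\xi)+q^2/2$ for all $q\in\real^3$. The function $d$ is $1$-Lipschitz, and $E(\xi-q)\ge E(\xi)-d(\xi)|q|$.

(b) Let $g\in C_0^\infty((-\infty,b^2/2))$ and $r\ge b|t|$. Then $g(H)\e^{-itH}$ differs from an operator of range $r$ by $O((1+r)^{-N})$ in norm, for every $N$.
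\end{lemma}

\begin{proof}
The first claim is $H(\xi\mp q)\ge0$. It gives $|\ev p|\le\sqrt{2\ev{H(\xi)}}$ for unit vectors. Testing $H(\xi+q)$ on approximate ground states of $H(\xi)$ we get $d(\xi+q)\le d(\xi)+|q|$. Hence $E(\xi-q)\ge\frac12(d(\xi)-|q|)_+^2\ge E(\xi)-d(\xi)|q|$.

For bounded real Lipschitz $\varphi(x)$ we have $\re \e^{\varphi}H\e^{-\varphi}\ge-\frac12\|\nabla\varphi\|_\infty^2$. Therefore $|(\Psi_1,\e^{-2sH}\Psi_2)|\le\e^{-r^2/4s}$ for unit vectors whose supports are at distance $r$. For a non-negative operator this bound implies that $\cos(\tau\sqrt{2H})$ has range $|\tau|$ \cite[Theorem 3.4]{CS08}. (The proof there uses only this scalar function of $s$, so it applies to $\F$-valued functions.) Now write $g(H)\e^{-itH}=\int d\tau\,c_t(\tau)\cos(\tau\sqrt{2H})$, where $c_t$ is the Fourier transform of $z\mapsto g(z^2/2)\e^{-itz^2/2}$. By non-stationary phase $c_t(\tau)=O((1+|\tau|)^{-N})$ for $|\tau|\ge b|t|$.
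\end{proof}

Let $\mfh_\si=L^2(\{\om\ge\si\})$ and $\F_\si=\Gamma(\mfh_\si)$. Let $\hil^{\as}$ be the set of vectors on which $W_t(h):=\e^{itH}W(\e^{-it\om}h)\e^{-itH}$ converges, as $t\to\infty$, for all $h\in\bigcup_{\si>0}\mfh_\si$. It is a closed subspace, invariant under translations and under the $W_+(h)$. The next lemma is standard, cf.\ \cite{DG04}. It relies on the following criterion \cite{Ch67}, \cite[Section 4]{DG00}: a regular representation of the canonical commutation relations is a multiple of the Fock representation if its number form $\int dk\,\|a(k)\Psi\|^2$ is finite on a dense set.

\begin{lemma}\label{asymptotic}
(a) $\hil_{c_0}\subset\hil^\as$.

(b) For $\si>0$ we have $\hil^\as=\V_\si\otimes\F_\si$, with $W_+(h)=1\otimes W(h)$ for $h\in\mfh_\si$. As $\si\to0$, the operators $1\otimes\dGa(\om)$ and $1\otimes\dGa(k)$ have limits $H^+_\ph$ and $P^+_\ph$. The operators
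\[
H^\el:=H-H^+_\ph,\qquad P^\el:=P-P_\ph^+
\]
commute with $H$, $P$ and all $W_+(h)$, and $H^\el\ge E(P^\el)$.

(c) Fix $\eps>0$ and a spectral subspace of $(H^\el,P^\el)$. The vectors $W_+(h)\Psi$, with $\Psi$ in this subspace and $\Psi=\one(H_\ph^+\le\eps)\Psi$, are total in it.
\end{lemma}

\begin{proof}
For $h\in C_0^\infty(\real^3\setminus\{0\})$ and $b<c_0$, the function $(\e^{-it\om}h,G_x)$ decays rapidly in $t$ when $|x|\le bt$. So (a) follows from Cook's method and Lemma~\ref{velocity}(b), and it extends to all $h$ by the energy bounds. These bounds also show that $W_+$ is regular and that $\int dk\,\om\|a_+(k)\Psi\|^2\le C\ev{H+1}_\Psi$. The criterion gives the factorization.

By covariance, $(H,P)$ is the sum of its restriction to $\V_\si$ and the free photon energy-momentum. The operators $1\otimes\dGa(\om)$ commute, increase as $\si\to0$, are bounded by $H$, and control the momenta. This gives (b). Finally, $\one(H^+_\ph-1\otimes\dGa(\om)\le\eps)$ acts only on $\V_\si$ and tends strongly to $1$. This gives (c).
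\end{proof}

By Lemma~\ref{velocity}(a), on $\hil_b$ with $b<c_0$,
\begin{equation}\label{Kbound}
K\ge H^\el-E(P^\el)+(1-b/c_0)H^+_\ph,\qquad |P-P^\el|\le H_\ph^+/c_0 .
\end{equation}
We put $\hil_b^+=\one(H^\el<b^2/2)\hil^\as$. By Lemma~\ref{asymptotic}(c) this is the closed span of the spaces $W_+(h)\hil_b$.

Next we describe the radiation. We regard
\[
a_t(k)=\e^{it\om}\e^{itH}a(k)\e^{-itH},\qquad F_t=\om^{1/2}a_t,\qquad F_\infty=\om^{1/2}a_+
\]
as maps from $\hil$ to $L^2(\real^3,dk;\hil)$. For $\Psi\in\hil^\as$ of bounded energy, $F_t\Psi\to F_\infty\Psi$ weakly and $\|F_\infty\Psi\|^2=\ev{H^+_\ph}_\Psi$. The field equation is
\begin{equation}\label{field}
\dot a_t(k)=-i\ka(k)\e^{it\om}\e^{-ikx(t)} .
\end{equation}
It is equivalent to $a(k)H=(H+\om)a(k)+\ka(k)\e^{-ikx}$. Suppose that $H\le e$ on $\Psi$, and that $\E$ is a spectral projection of $H$ on which $H+\om(k)\ge e+\eps$. Then we obtain the pull-through formula
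\begin{equation}\label{pull}
\E a(k)\Psi=-\ka(k)\int_0^\infty ds\,\E\,\e^{-s(H+\om)}\e^{-ikx}\e^{sH}\Psi .
\end{equation}
It also holds fiberwise.

Fix $m\in C_0^\infty((-1,2))$ equal to one on $[0,1]$, and $g_0\in C_0^\infty((-\infty,c_0^2/2))$ equal to one on $[0,c_0^2/4]$. The operator $\bar F_t:=m(\om)g_0(H)F_t$ is bounded uniformly in $t$, since $(H_\ph+\om+1)^{-1/2}a(k)=a(k)(H_\ph+1)^{-1/2}$.

Write $k=\om n$ with $\om(n)=1$, so that $dk=\om^2d\om\,dn$ and $|n|\le1/c_0$. The map $h\mapsto\one(\om>0)\,\om h(\om n)$ embeds $L^2(\real^3)$ into functions of $\om\in\real$ and $n$. There we define the \emph{retarded time} $u=-i\partial_\om$. A function $\chi(\om)$ acts as a convolution in $u$. If $\chi$ has support in $[-2,2]$ and $|\chi^{(j)}|\le C_jR^{j+1}$, then
\begin{equation}\label{pseudolocal}
\|\one_A(u)\chi(\om)\one_B(u)\|\le C_NR^2\big(R/\mathrm{dist}(A,B)\big)^N .
\end{equation}

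\begin{lemma}\label{Huygens}
Let $A\subset\real$ be at distance $D>0$ from $[s-r/c_0,s+r/c_0]$. Then
\begin{equation}\label{H1}
\|\one_A(u)\dot F_s\Phi\|\le CD^{-3/2}\|\Phi\|+C\|\one(|x|>r)\e^{-isH}\Phi\| .
\end{equation}
Let $\Lambda>1$ and $8b/c_0\le1-1/\Lambda$. Let $\Phi\in\hil_{2b}$, $\|\Phi\|\le1$, satisfy $\|\one(|x|>2bs)\e^{-isH}\Phi\|\le C_Ns^{-N}$ for $s\ge t$. Then for $t\le s\le s'\le\infty$
\begin{equation}\label{H2}
\|\one(u>\Lambda s')(F_{s'}-F_s)\Phi\|+\|\one(u<s/\Lambda)(F_{s'}-F_s)\Phi\|\le C_*s^{-1/2}.
\end{equation}
The same bounds hold for $\bar F$.
\end{lemma}

\begin{proof}
In the new variables, $\dot F_s$ is a multiple of $|n|^{-1/2}\om_+\hat\rho(\om n)\e^{i\om(s-n\cdot x(s))}$. The Fourier transform of $\om_+\hat\rho(\om n)$ is $O((1+|u|)^{-2})$. This gives \eqref{H1}, and \eqref{H2} follows by integration in time.
\end{proof}

\begin{lemma}\label{exponential}
Let $\E\le\one(H\le1)$ be a spectral projection of $(H,P)$. Let $V$ be a triple of commuting bounded self-adjoint operators on its range, commuting with $H$, and suppose that $\|\E(p-V)\E\|\le\nu$. Let $|k|\le1$, $\Phi=\one(H\le1)\Phi$, $\|\Phi\|\le1$ and $\sup_s\|(1-\E)\e^{-ikx(s)}\Phi\|\le\eta$. Then
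\[
\Big\|\frac{d}{ds}\,\e^{isk\cdot V}\E\,\e^{-ikx(s)}\Phi\Big\|\le C|k|(\nu+\eta+|k|).
\]
\end{lemma}

\begin{proof}
Use $[H,\e^{-ikx}]=-(k\cdot p+k^2/2)\e^{-ikx}$ and insert $\E+(1-\E)$ to the right of $p$.
\end{proof}

The spectral information we need is proven in Appendix~\ref{A}. We set $\gamma=\ka/\om$. In a fiber we define $Y_I=\int_{\om\in I}dk\,\om\,(a(k)+\gamma(k))^*(a(k)+\gamma(k))$.

\begin{proposition}\label{spectral}
There are constants $\theta\in(0,1)$ and $L_0\ge1$ of type $C$, and there is $\si_0>0$, such that the following holds for $d(\xi)\le\si_0$ and $\si_j=\theta^j\si_0$.
\begin{enumerate}
\item[(a)] $\dGa(\om\one(\om<\si))\le C(K+\si)$ for $0<\si\le\si_0$.
\item[(b)] For $\si=\si_j$ there is a unit vector $\psi_\si(\xi)\in\F_\si$ whose projection $\Pi_\si$, tensored with the identity on the modes $\om<\si$, satisfies $1-\Pi_\si\le CK/\si+1/8$.
\item[(c)] $E$ is differentiable at $\xi$, $\nabla E$ is $\frac12$-H\"older on $\{d\le\si_0\}$, and for $|n|=1$ and $0<\eps\le1$
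\[
\pm n\cdot(p-\nabla E(\xi))\le C_*\eps^{1/3}(1+K/\eps).
\]
\item[(d)] If $L_0\eps\le\si_0$ and $\Phi=\one(\eps\le K\le4\eps)\Phi$ is a unit vector, then $\ev{Y_{(0,L_0\eps)}}_\Phi\ge\eps/16$.
\item[(e)] Let $\psi=\psi_\si(\xi)$, with the vacuum in the modes $\om<\si$. Then
\[
\ev{H(\xi+q)}_\psi\le E(\xi+q)+C_*(\si+\si^{1/3}|q|+|q|^{3/2}+q^2),
\]
$\|a(k)\psi\|\le2|\ka|/\om$, and $\|\one(u>t)\om^{1/2}a\psi\|^2\le C(\log\si)^2/t$.
\end{enumerate}
Given $v_0<1$, there is $\la_0>0$ such that $\si_0$ can be chosen uniformly in $|v|\le v_0$ and $|\la|\le\la_0$.
\end{proposition}

Fix an even Schwartz function $\zeta\ge0$ with $\int\zeta=1$ and Fourier transform supported in $[-1,1]$. We put
\[
\Theta(s)=\int_{-\infty}^s\zeta,\qquad F^R_t=\int ds\,\zeta(s)F_{t+Rs}.
\]
The next proposition is proven in Appendix~\ref{B}. Parts (a) and (b) say that radiation emitted at different times is almost orthogonal. Part (c) says that the time-averaged field carries a fixed fraction of the energy above the mass shell.

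\begin{proposition}\label{radiation}
Let $\|\Phi\|\le1$, $0<\si\le1$ and $U_s=m(\om/\si)g_0(H)F_s\Phi$.
\begin{enumerate}
\item[(a)] $|(\dot U_s,\dot U_{s'})|\le C\la^2\min(\si,|s-s'|^{-1})^3$. With a different constant, this holds for any $g\in C_0^\infty((-\infty,c_0^2/2))$ in place of $g_0$.
\item[(b)] Let $\pi(s)=\re\int ds'\,(\dot U_s,\dot U_{s'})$ and $\ell\ge1/\si$. For real integrable $\vartheta_1,\vartheta_2$ with $\|\vartheta_i'\|_1\le C$ and $\|\vartheta_i'\|_\infty\le C/\ell$,
\[
\Big|\re\Big(\int\vartheta_1\dot U,\int\vartheta_2\dot U\Big)-\int\vartheta_1\vartheta_2\,\pi\Big|\le C\ell^{-1}\log(2+\si\ell).
\]
\item[(c)] There is a constant $L$ of type $C$ with the following property. Let $b$ be small, $\Phi\in\hil_{2b}$ and $R\ge L/b^2$. Then for all $t$ and all intervals $I$ with $|I|\ge LR$,
\[
\|F^R_t\Phi\|^2\le C\ev K_\Phi+C\frac{\log R}{R},\qquad
\ev K_\Phi\le\frac{144}{|I|}\int_Idt\,\|F_t^R\Phi\|^2+C\frac{\log R}{R}.
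\]
\end{enumerate}
\end{proposition}

\section{Relaxation to the mass shell}\label{Relax}

Let $\de=1/6000$. We fix $\Lambda>1$ with $\Lambda^{20}\le2$, to be specified in the proof of Proposition~\ref{decay}. Then we fix $b$ so small that $3b\le\si_0$ and that the results of Section~\ref{Prelim} apply.

Let $T_0$ be large. We call $\Psi\in\hil_b$, $\|\Psi\|\le1$, \emph{admissible} if for all $t\ge T_0^{1-\de}$ and $\si>0$
\begin{gather}
\sup_{0\le s\le t}\|\one(|x|>2bt)\e^{-isH}\Psi\|\le C_Nt^{-N},\label{A1}\\
\|\one(u>\Lambda t)F_t\Psi\|^2\le C_*t^{-1+\de},\qquad \|\one(\om<\si)F_0\Psi\|^2\le C_*\si .\label{A2}
\end{gather}
The first bound in \eqref{A2} expresses the absence of incoming radiation. The constants below depend on $\Psi$ only through those in \eqref{A1} and \eqref{A2}. In particular they do not depend on $T_0$.

\begin{lemma}\label{supply}
Let $\Psi_0=\varphi(x)\e^{-ix\cdot\dGa(k)}\psi$, where $\varphi\in L^2(\real^3)$ and $\psi\in\F$ are unit vectors, $\varphi$ is supported in $|x|\le T_0^{5/6}$, and $\ev H_{\Psi_0}\le C_*$. Suppose that
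\[
\|\one(u>t/2)\om^{1/2}a\psi\|^2\le C_*t^{-1+\de},\qquad \|\one(\om<\si)\om^{1/2}a\psi\|^2\le C_*\si
\]
for $t\ge T_0^{1-\de}$ and $\si>0$. Then $\Psi=g(H)\Psi_0$ is admissible for $g\in C_0^\infty((-\infty,b^2/2))$, $|g|\le1$. If $a\psi\in L^2$, then $a\Psi\in L^2$.
\end{lemma}

\begin{proof}
Lemma~\ref{velocity}(b) gives \eqref{A1}. Writing $g(H)=\int ds\,\check g(s)\e^{-isH}$, we have
\[
F_0\Psi=\int ds\,\check g(s)\,\e^{-is(H+\om)}\Big(F_0\Psi_0+\int_0^sds'\,\dot F_{s'}\Psi_0\Big).
\]
By \eqref{field} this gives the second bound in \eqref{A2} and the last claim.

Since $\|p\,\e^{-isH}\Psi_0\|\le C_*$, we have $\|(|x|-T_0^{5/6})_+\e^{-isH}\Psi_0\|\le C_*|s|$. Hence \eqref{H1} yields $\|\one(u>3t/4)\dot F_s\Psi_0\|\le C_*(1+|s|)/t$ for $|s|\le t/8$. Moreover, $F_0\Psi_0$ arises from $\om^{1/2}a\psi$ by shifts of $u$ of size at most $T_0^{5/6}/c_0$. Thus $\|\one(u>t)F_0\Psi\|^2\le C_*t^{-1+\de}$. Finally, $\|\one(u>\Lambda t)(F_t-F_0)\Psi\|\le C_*t^{-1/2}$ by \eqref{H1} and \eqref{A1}.
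\end{proof}

Let $\mathcal D$ be the span of the vectors $g(H)\Psi_0$ with $\varphi\in C_0^\infty$ and $\psi=a^*(h_1)\cdots a^*(h_l)\Omega$, $h_i\in C_0^\infty(\real^3\setminus\{0\})$. It is dense in $\hil_b$, and each of its elements is a multiple of an admissible vector for some $T_0$.

We now define the map which removes outgoing photons. Let
\[
T\ge T_0,\qquad R=T^{1-2\de},\qquad T^{1-\de}\le t\le T,\qquad t_j=\Lambda^{2j}t .
\]
We call a quantity \emph{negligible} if it is $O(T^{-N})$ for all $N$. Choose $0\le\chi\le1$ supported in $[1/R,2]$, equal to one on $[2/R,1]$, with $|\chi^{(j)}|\le C_jR^j$. On the one-photon space we set
\[
q=\chi(\om)\,\Theta\big((t_1-u)/R\big)\,\chi(\om),\qquad j_0=1-q,\qquad j_1=(1-j_0^2)^{1/2}.
\]
Then $0\le q\le1$, $q$ acts in $\mfh_{1/R}$, and $q$ changes $\om$ by at most $1/R$. Let $\check\Gamma:\F\to\F\otimes\F$ be the second quantization of the isometry $h\mapsto j_0h\oplus j_1h$ \cite{DG99}. We define isometries
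\[
\U_s=(\e^{isH}\e^{-isH_\ph}\otimes1)\,\check\Gamma\,\e^{isH_\ph}\e^{-isH}\ \text{ on }\hil,\qquad
\U=1\otimes\check\Gamma\ \text{ on }\hil^\as=\V_{1/R}\otimes\F_{1/R}.
\]
They take values in $\hil\otimes\F$, and the second factor receives the removed photons. By construction $\U_s$ intertwines functions of $x(s)$, and $\U$ intertwines every operator which commutes with all $W_+(h)$. Moreover,
\begin{equation}\label{intertwine}
a_s\,\U_s=\U_s\,j_0a_s,\qquad a_+\U=\U\,j_0a_+ .
\end{equation}
The following lemma is proven in Appendix~\ref{C}.

\begin{lemma}\label{reset}
Let $\Psi$ be admissible and $\Phi=\U\Psi$. Then $\Phi\in\hil_{2b}\otimes\F$, and for $s\ge t_2$ and $|k|\le1$
\[
\|\Phi-\U_s\Psi\|\le C_Ns^{-N},\qquad
\|\U\one_{3b}\e^{-ikx(s)}\Psi-\e^{-ikx(s)}\Phi\|\le C_*|k|+C_Ns^{-N}.
\]
\end{lemma}

\begin{proposition}\label{decay}
Let $\Psi$ be admissible, $T\ge T_0$, and let $\U$ be defined with $t=T$. Then
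\begin{equation}\label{rate}
\|\one(u>T)F_\infty\Psi\|^2+\ev K_{\U\Psi}\le C_*T^{-1+6\de}.
\end{equation}
Consequently $H^\el=E(P^\el)$ on $\hil_b^+$.
\end{proposition}

\begin{proof}
Let $t\in[T^{1-\de},T]$ be arbitrary for now. We write
\[
\Phi=\U\Psi,\qquad F=F_\infty\Psi,\qquad e(t)=\|\one(u>t)F\|^2,\qquad \eps^2=T^{-1+6\de},\qquad \mu^2=\ev K_\Phi .
\]
We also decompose
\[
\tilde j:=\om^{1/2}j_0\om^{-1/2}=(1-\chi^2)+\tilde r,\qquad
\tilde r=\om^{1/2}\chi\,\Theta\big((u-t_1)/R\big)\,\chi\om^{-1/2}.
\]
Without its factors $\om^{\pm1/2}$, the operator $\tilde r$ is a contraction which lives on $\om\ge1/R$ and changes $\om$ by at most $1/R$. A dyadic decomposition in $\om$ therefore gives $\|\tilde r\|\le C$. By \eqref{pseudolocal}, up to negligible errors, $\tilde r$ and $m(\om)\tilde j$ move $u$ by less than any fixed multiple of $t$. For the same reason $\tilde r\,\one(u<t)$ and $\one(u>t_2)(1-\tilde j)$ are negligible.

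By \eqref{intertwine}, $F_\infty\Phi=\U\tilde jF$. By \eqref{Kbound} it follows that
\begin{equation}\label{upper}
\|F_\infty\Phi\|^2\le2\mu^2,\qquad e(t_2)\le2\mu^2+C_*\eps^2 .
\end{equation}

\emph{Step 1: the energy of $\Phi$ escapes.} We claim that
\begin{equation}\label{escape}
\mu^2\le C\|\one(u<t_7)F_\infty\Phi\|^2+C_*\eps^2 .
\end{equation}
By Lemma~\ref{reset} and \eqref{A1}, the bound \eqref{H2} applies to $\Phi$ from time $t_2$ on. Since $\bar F_{t_2}$ is bounded, $\bar F_{t_2}\Phi$ equals $g_0(H)\U_{t_2}m(\om)\tilde jF_{t_2}\Psi$ up to a negligible term. Hence \eqref{A2} gives
\begin{equation}\label{noincoming}
\|\one(u>t_3)\bar F_{t_2}\Phi\|\le C_*\eps .
\end{equation}

Take $s\in[t_5,t_6]$ and put
\[
A'=F^R_{t_3}\Phi,\qquad A=F^R_s\Phi,\qquad B=F_\infty\Phi-A .
\]
The operator $F^R_s(k)$ changes the energy by $-\om$, up to $1/R$. So we may replace $F$ by $\bar F$ in these three vectors, and then the tails of $\zeta$ are negligible. From \eqref{H2} and \eqref{noincoming},
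\begin{equation}\label{supports}
\|\one(u>t_4)A'\|+\|\one(u>t_7)A\|+\|\one(u<t_4)B\|\le C_*\eps .
\end{equation}
By Proposition~\ref{radiation}(c) and \eqref{upper}, all three vectors have norm at most $C_*(\mu+\eps)$. Therefore $|(A',B)|\le C_*\eps(\mu+\eps)$.

Next we use Proposition~\ref{radiation}(b) with $\si=1$ and $\ell=R$. Write $\Theta_s(r)=\Theta((r-s)/R)$. For $s'\ge2s$,
\[
A-A'=\int(\Theta_{t_3}-\Theta_s)\dot U,\qquad F^R_{s'}\Phi-A=\int(\Theta_s-\Theta_{s'})\dot U .
\]
The product of the two weights is $\vartheta^2$, where $\vartheta=(\Theta_s(1-\Theta_s))^{1/2}$, up to a function negligible in $L^1$. The square root of a non-negative function with bounded second derivative is Lipschitz. So $\vartheta$ is a product of two monotone $C/R$-Lipschitz functions, and (b) applies to it as well. As $\pi$ is bounded, we get
\[
\re(A-A',F^R_{s'}\Phi-A)\ge\Big\|\int\vartheta\,\dot U\Big\|^2-C_*\eps^2\ge-C_*\eps^2 .
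\]
Letting $s'\to\infty$ and adding the bound on $(A',B)$ gives $\re(A,B)\ge-C_*\eps(\mu+\eps)$. With \eqref{supports} this yields
\[
\|A\|^2\le\|A\|\,\|\one(u<t_7)F_\infty\Phi\|+C_*\eps(\mu+\eps).
\]
Now average over $s\in[t_5,t_6]$ and use Proposition~\ref{radiation}(c). This proves \eqref{escape}.

\emph{Step 2: the escaping energy belongs to a window of $F$.} Up to a negligible term,
\[
\|\one(u<t_7)\tilde rF\|\le C\|\one(t<u\le t_8)F\| .
\]
On the support of $F$ we have $1-\chi^2=\chi_-(\om)$, where $\chi_-$ is a cut-off to $|\om|\le2/R$. By \eqref{pseudolocal}, \eqref{H2}, \eqref{A2} and \eqref{field},
\[
\|\one(u<t_7)\chi_-F\|\le\|\chi_-F_{t_9}\Psi\|+C_*t^{-1/2}\le C_*(R^{-1/2}+TR^{-3/2}+t^{-1/2})\le C_*\eps .
\]
Thus \eqref{escape} becomes
\begin{equation}\label{window}
\mu^2\le C\big(e(t)-e(t_8)\big)+C_*\eps^2 .
\end{equation}

\emph{Step 3: iteration.} Since $e(t_8)\le e(t_2)$, the bounds \eqref{upper} and \eqref{window} give
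\[
e(\Lambda^{16}t)\le\frac{C_2}{1+C_2}\,e(t)+C_*\eps^2 ,
\]
where $C_2$ does not depend on $\Lambda$ or $b$. Choose $\Lambda$ so close to one that $C_2/(1+C_2)\le\Lambda^{-16/\de}$. Iterating from $t=T^{1-\de}$ up to $T$ we get $e(T)\le C_*(T^{-1}+\eps^2)$. Then \eqref{window} with $t=T$ proves \eqref{rate}.

The expectation of $H^\el-E(P^\el)\ge0$ is the same in $\Psi$ and in $\U\Psi$. By \eqref{Kbound} and \eqref{rate} it vanishes for $\Psi\in\mathcal D$. This operator commutes with the $W_+(h)$, so it vanishes on $\hil_b^+$.
\end{proof}

\section{Particle detectors}\label{Detect}

From now on $\U$ is defined with $t=T$. We put $v^+=\nabla E(P^\el)$ on $\hil^+_{3b}$. By \eqref{Kbound} and Proposition~\ref{spectral}(c),
\begin{equation}\label{vplus}
|v^+-\nabla E(P)|\le C_*K^{1/2}\quad\text{on }\hil_{3b}.
\end{equation}

\begin{proposition}\label{electron}
Let $\Psi$ be admissible and $|k|\le T_0^{-2}$. Then
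\begin{equation}\label{V}
\|(\e^{-ikx(s)}-\e^{-isk\cdot v^+})\Psi\|\le C_*|k|^{1/12},\qquad 0\le s\le4|k|^{-11/10}.
\end{equation}
If moreover $\ev K_\Psi\le C_*/T_0$ and $\|(\e^{-ikx}-1)\Psi\|\le C_*(|k|T_0^{5/6}+T_0^{-1/6})$ for all $k$, then \eqref{V} holds for $|k|\le T_0^{-10/11}$. For $s=2T$, $T\ge T_0$, the bound \eqref{V} carries over to $\U\Psi$, up to a negligible term. Finally, for $f\in C_0^\infty(\real^3)$,
\[
\slim_{t\to\infty}f(x(t)/t)=f(v^+)\quad\text{on }\hil_b^+ .
\]
\end{proposition}

\begin{proof}
Let $Z(s)=\e^{isk\cdot v^+}\one_{3b}\e^{-ikx(s)}$. The Helffer--Sj\"ostrand formula gives $\|[g(H),\e^{-ikx}]\|\le C_g|k|$ for $g\in C_0^\infty$ and $|k|\le1$. Hence $\|(1-\one_{3b})\e^{-ikx}\one_{2b}\|\le C_*|k|$.

Consider $\Phi\in\hil_{2b}\otimes\F$ with $\|\Phi\|\le1$ and $\ev K_\Phi\le C_*T^{-5/6}$, and let $|k|\le T^{-5/6}$. We apply Lemma~\ref{exponential} with $\E=\one_{3b}\one(K\le T^{-1/2})$ and $V=v^+$. By Proposition~\ref{spectral}(c) and \eqref{vplus} we can take $\nu=C_*T^{-1/6}$. Applying $\e^{-ikx(s)}$ to $\Phi$ raises $\ev K$ by at most $C|k|$, so Chebyshev's inequality allows $\eta=C_*T^{-1/6}$. Thus
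\begin{equation}\label{increment}
\|(Z(s)-Z(s'))\Phi\|\le C_*(T^{-1/6}+|k|T^{5/6}),\qquad 0\le s,s'\le4T .
\end{equation}
By Proposition~\ref{decay} this applies to $\Phi=\U\Psi$. By Lemma~\ref{reset}, and because $\U$ intertwines $v^+$, the bound \eqref{increment} then holds for $\Psi$ itself when $s,s'\in[2T,4T]$ and $T\ge T_0$.

For $|k|\le T_0^{-2}$ and $s\le2|k|^{-1/2}$, \eqref{A1} gives $\|(Z(s)-1)\Psi\|\le C_*|k|^{1/2}$. Adding the increments for dyadic $T$ between $|k|^{-1/2}$ and $|k|^{-11/10}$ gives \eqref{V}. Under the additional hypotheses, and for $T_0^{-2}\le|k|\le T_0^{-10/11}$, we use \eqref{increment} with $\Phi=\Psi$ on $[0,4T_0]$ and add the increments with $T\ge T_0$. The statement about $\U\Psi$ follows from Lemma~\ref{reset}.

Taking $k=\eta/t$ in \eqref{V} and integrating against $\hat f(\eta)$ proves the last claim on $\mathcal D$. It extends to $\hil_b^+$ because $W_t(h)$ commutes with $x(t)$ and $W_+(h)$ commutes with $v^+$.
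\end{proof}

For the photon detector we work in the original frame. The hypotheses of the next proposition are verified in Section~\ref{Complete}.

\begin{proposition}\label{photon}
Let $v=0$ and $\Sigma<1/2$, and suppose that parts (a) and (b) of Theorem~\ref{main} hold. Let $g,\chi\in C_0^\infty(\real^3)$ be real. Assume that $g$ vanishes near zero, that $\chi=1$ on the unit sphere, and that $\chi=0$ near the closure of $\nabla E(S_\Sigma)$. Then on vectors of bounded energy in $\hil^+$ the strong limit $C^+_g(\chi)$ exists and equals $\int dk\,g(k)^2a_+^*(k)a_+(k)$.
\end{proposition}

\begin{proof}
Let $B_t=g\chi(y/t)g$ and $\Gamma_t=\e^{itH}\Gamma(\e^{irB_t})\e^{-itH}$, where $r\in\real$. Take $\Psi$ with $H<\Sigma$ and $K\le\eps$, where $\eps$ is much smaller than $(1-\sqrt{2\Sigma})\inf\{|k|\,|\,g(k)\ne0\}$. Then $ga_+\Psi=0$.

By Lemma~\ref{velocity}(a), formula \eqref{pull} applies fiberwise with $\E=1$. It shows that $k\mapsto g(k)\e^{ikx}a(k)\e^{-itH}\Psi$ is bounded and continuous, uniformly in $t$. Hence the part of $g\,a\,\e^{-itH}\Psi$ in the region $|y-x|>D$ tends to zero as $D\to\infty$, uniformly in $t$. By (b), $x/t$ concentrates away from the support of $\chi$. So $B_t\,a\,\e^{-itH}\Psi\to0$, and
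\[
\|(\Gamma_t-1)\Psi\|^2\le2|r|\,\ev{\dGa(|B_t|)}_{\e^{-itH}\Psi}\to0 .
\]

Since $\e^{it\om}B_t\e^{-it\om}\to g^2$ strongly, we obtain $\Gamma_tW_+(h)\Psi\to W_+(\e^{irg^2}h)\Psi$. These vectors $W_+(h)\Psi$ are total in $\hil^+$ by Lemma~\ref{asymptotic}(c). Thus $\Gamma_t$ converges strongly to the group generated by $\int g^2a_+^*a_+$. On vectors of bounded energy the generators of $\Gamma_t$ have uniformly bounded fourth moments, because $\dGa(B_t)^4\le CH_\ph^4$. Therefore the generators converge on such vectors.
\end{proof}

\section{Asymptotic completeness}\label{Complete}

We first prove completeness near the bottom of the spectrum in an arbitrary moving frame.

\begin{theorem}\label{local}
Let $\la\in\real$ and $|v|<1$, and let $b$ be as in Section~\ref{Relax}. Then parts (a) and (b) of Theorem~\ref{main} hold in the moving frame, with $\hil^+=\hil_b^+$, $\Sigma=b^2/2$ and $\om$ in place of $|k|$. Given $v_0<1$, the number $b$ can be chosen uniformly in $|v|\le v_0$ and $|\la|\le\la_0(v_0)$.
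\end{theorem}

\begin{proof}
The uniformity follows from that of $\si_0$. Part (b) is Proposition~\ref{electron}, and $H^\el=E(P^\el)$ by Proposition~\ref{decay}. It remains to identify the representation of $W_+$ and $P^\el$.

\emph{Step 1: the photon cloud.} Let $\gamma^+(k)=\ka(k)/(\om-k\cdot v^+)$ and $\Psi\in\mathcal D$. We show that $(a_+-\gamma^+)\Psi\in L^2(dk;\hil)$. Let $\chi_\tau$ be a smooth cut-off to $\tau\le\om\le4\tau$, with $\tau$ small, and put $T=\tau^{-21/20}$. By \eqref{rate}, \eqref{H2} and \eqref{pseudolocal},
\[
\|\one(u>2T)\chi_\tau a_+\Psi\|+\|\one(u\le2T)\chi_\tau(a_+-a_{8T})\Psi\|\le C_*\tau^{-1/2}T^{-1/2+3\de}\le C_*\tau^{1/50}.
\]
By \eqref{field}, \eqref{V} and $\|\chi_\tau\ka\|\le C\tau$,
\[
\big\|\chi_\tau\big(a_{8T}-a-\gamma^++\gamma^+\e^{8iT(\om-k\cdot v^+)}\big)\Psi\big\|\le C_*T\tau^{13/12}=C_*\tau^{1/30}.
\]
Up to negligible tails, $\chi_\tau\gamma^+\Psi$ lies in $|u|\le T$ and $\chi_\tau\gamma^+\e^{8iT(\om-k\cdot v^+)}\Psi$ lies in $u\ge3T$. Altogether
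\[
\|\chi_\tau(a_+-\gamma^+)\Psi\|\le\|\chi_\tau a\Psi\|+C_*\tau^{1/50},
\]
which is square summable over dyadic $\tau$.

The operators $W_+(h)\e^{-2i\re(\gamma^+,h)}$ form a regular representation on $\hil_b^+$. We have shown that its number form is finite on the total set of vectors $W_+(h)\Psi$, $\Psi\in\mathcal D$. By the criterion stated before Lemma~\ref{asymptotic},
\[
\hil_b^+=\V\otimes\F,\qquad a_+=1\otimes a+\gamma^+,
\]
and $P^\el$ acts on $\V$. We must still show that $P^\el$ on $\V$ has multiplicity one and that its spectral measure is equivalent to Lebesgue measure on $S_\Sigma$.

\emph{Step 2: multiplicity one.} Let $\Psi\in\mathcal D$, $\Phi=\U\Psi$ and $s=2T$. Let $\tau$ be the largest $\si_j$ below $T^{-1+1/500}$. For $z\in\real^3$ define the one-photon functions
\[
h^0(z)=-i\one(\om<2\tau)\,\ka\int_0^sdr\,\e^{ir(\om-k\cdot z)},\qquad
h(z)=\e^{isk\cdot z}\one(\om<\tau)\,j_0h^0(z).
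\]
Apply \eqref{V} to the pairs $(k,r)$ and $(rk/s,s)$. With \eqref{field} this gives
\[
\|\one(\om<2\tau)a_s\Psi-h^0(x(s)/s)\Psi\|\le\|\one(\om<2\tau)a\Psi\|+C_*T\tau^{13/12}\to0
\]
as $T\to\infty$. Since $j_0$ changes $\om$ by at most $1/R\le\tau$, \eqref{intertwine} yields
\begin{equation}\label{coherent}
\big\|\big(\one(\om<\tau)\e^{ikx(s)}a_s-h(x(s)/s)\big)\U_s\Psi\big\|\to0 .
\end{equation}

The derivatives of $h$ up to order five are $O(T^{6/500})$ in $L^2(dk)$. By Proposition~\ref{electron},
\[
\|(\e^{-i\eta x(s)/s}-\e^{-i\eta\cdot v^+})\Phi\|\le C_*(1+|\eta|)T^{-1/12}\quad\text{for all }\eta\in\real^3 .
\]
Also $\one(|x(s)|>s)\Phi$ and $\Phi-\U_s\Psi$ are negligible. Cutting $h$ off outside the unit ball and using its Fourier integral, we may therefore replace $x(s)/s$ in \eqref{coherent} by $v^+$. By \eqref{vplus} and \eqref{rate} we may then replace it by $\nabla E(P)$. (Here $h(v^+)$ and $h(\nabla E(P))$ are set to zero outside $\hil^+_{3b}$ and $\{d(P)\le3b\}$, respectively.)

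After this replacement, the square of \eqref{coherent} is the expectation, in $\e^{-isH}\U_s\Psi$, of a shifted number operator of the modes $\om<\tau$ in each fiber. This operator dominates $1-\Pi'$, where $\Pi'$ projects onto one coherent vector of these modes. Moreover $\ev K_\Phi/\tau\to0$, so Proposition~\ref{spectral}(b) controls the modes $\om\ge\tau$. Thus the projections $\Pi^{(T)}=\e^{isH}(\Pi_\tau\otimes\Pi')\e^{-isH}$ have rank at most one in each fiber, do not depend on $\Psi$, and satisfy
\begin{equation}\label{rankone}
\liminf_{T\to\infty}\|\Pi^{(T)}\U\Psi\|^2\ge\tfrac78\|\Psi\|^2 .
\end{equation}
By density this holds for all $\Psi\in\hil_b$.

Suppose that the multiplicity is not one. Then there is a partial isometry $X\ne0$ on $\V$ which commutes with $P^\el$ and satisfies $X^2=0$. Extend $X\otimes1$ by zero to $\hil$. It commutes with $H$, $P$ and $W_+$, and $\U$ intertwines it. Choose a unit vector $\Psi\in\hil_b$ with $X^*X\Psi=\Psi$. In each fiber $X^*X$ and $XX^*$ are mutually orthogonal projections, and $\Pi^{(T)}$ has rank at most one. Hence
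\[
\|\Pi^{(T)}\U\Psi\|^2+\|\Pi^{(T)}\U X\Psi\|^2\le1 ,
\]
which contradicts \eqref{rankone}.

\emph{Step 3: absolute continuity.} We use a smoothing argument of the type known from \cite{DR14}. Let $\mu$ be the distribution of $P^\el$ in an admissible vector $\Psi$. Suppose that \eqref{V} holds for $|k|\le r_0$, where $r_0\le T_0^{-10/11}$. For $r\le r_0$ put $T=r^{-11/10}$, and let $\mu_T$ be the distribution of $P$ in $\U\Psi$.

The operator $\e^{-ikx(2T)}$ shifts $P$ by $-k$, whereas $v^+$ commutes with $P$. So Proposition~\ref{electron} gives, in total variation,
\[
\|\mu_T(\cdot+k)-\mu_T\|\le C_*r^{1/12}\quad\text{for }|k|\le r .
\]
In $\U\Psi$ the operator $P^\el$ still has distribution $\mu$. By \eqref{Kbound} and \eqref{rate},
\[
\ev{|P-P^\el|}_{\U\Psi}\le C_*T^{-1+6\de}\le C_*r^{13/12}.
\]
Let $\varphi_r$ be a smooth mollifier supported in $|k|\le r$. It follows that both $\mu*\varphi_r$ and $\mu*\varphi_{r/2}$ are within $C_*r^{1/12}$ of $\mu_T$. Summing over dyadic $r$, we see that $\mu$ is absolutely continuous and
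\begin{equation}\label{smooth}
\|\mu-\mu*\varphi_{r_0}\|\le C_*r_0^{1/12}.
\end{equation}
As $\mathcal D$ is dense in $\hil_b$, the spectral measure of $P^\el$ on $\hil_b^+$ is absolutely continuous.

\emph{Step 4: almost every momentum occurs.} Let $B\subset S_\Sigma$ have positive Lebesgue measure, and let $\xi_0\in B$ be a point of density. Let $\si$ be the largest $\si_j$ below $1/T_0$. In Lemma~\ref{supply} take $\psi=\psi_\si(\xi_0)$, let $\varphi$ be $\e^{i\xi_0x}$ times a fixed bump function dilated to width $T_0^{5/6}$, and let $g=1$ near $E(\xi_0)$.

By Proposition~\ref{spectral}(e), $\Psi=g(H)\Psi_0$ is admissible with constants independent of $T_0$, and $\ev K_{\Psi_0}\le C_*/T_0$. Consequently $\ev{|H-E(\xi_0)|}_{\Psi_0}\le C_*T_0^{-5/6}$ and $\|\Psi-\Psi_0\|^2\le C_*T_0^{-5/6}$. So the additional hypotheses of Proposition~\ref{electron} hold, and \eqref{smooth} is valid with $r_0=T_0^{-10/11}$.

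Since $\ev K_\Psi\ll r_0\ll T_0^{-5/6}$, the measure $\mu*\varphi_{r_0}$ differs by $o(1)$ in total variation from the distribution of $P$ in $\Psi_0$. The latter is a fixed integrable profile, centered at $\xi_0$ and scaled by $T_0^{-5/6}$. Hence $\mu(B)\to1$ as $T_0\to\infty$, and $\one_B(P^\el)\ne0$.

Steps 2--4 identify $\V$ with $L^2(S_\Sigma,d\xi)$ and $P^\el$ with $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a),(b)]
Case (i) is Theorem~\ref{local} with $v=0$.

In case (ii) we work in the original frame, normalized so that $E_0=0$ and $\Sigma<1/2$. By Lemma~\ref{asymptotic}, $\hil^+=\one(H^\el<\Sigma)\hil^\as$. Fix $\Sigma'\in(\Sigma,1/2)$. In this proof constants may depend on $\Sigma$ and $\Sigma'$.

Let $(e,\xi)$, with $e\le\Sigma$, be in the joint spectrum of $(H^\el,P^\el)$. By \eqref{Kbound}, all points $(E(\xi),\xi)$ with $\xi\in S_\Sigma$ are of this kind. By Lemma~\ref{asymptotic}(c), for every small $\eps$ there is a unit vector $\Psi$ on which $|H-e|$, $|P-\xi|$ and $H^+_\ph$ are at most $\eps$.

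Let $U_t=m(\om)g(H)F_t\Psi$, with $g\in C_0^\infty((-\infty,1/2))$ equal to one on $[0,\Sigma']$. By \eqref{pull}, $\|F_t\Psi-U_t\|\le C|\la|$. The weak limit $U_\infty$ of $U_t$ has norm at most $\sqrt\eps$. By Proposition~\ref{radiation}(a), $|(U_t-U_0,U_\infty-U_t)|\le C\la^2$. Therefore
\[
\|U_\infty-U_t\|^2\le C\la^2+|(U_\infty-U_0,U_\infty-U_t)|,
\]
and the last term tends to zero. Thus $\ev{H_\ph}\le C(\la^2+\eps)$ in $\e^{-itH}\Psi$ for large $t$.

The additive constant in $H$ is $O(\la^2)$, and $H_\ph^{1/2}p$ is $H$-bounded. Computing $\ev H$ in this state and letting $\eps\to0$, we get $|e-\xi^2/2|\le C|\la|$. For small $\la$ this gives $|\xi|\le v_0:=\sqrt{2\Sigma'}<1$. With $v=\xi$ we have $\inf\si(H-v\cdot P)\ge-v^2/2-C\la^2$, and so
\[
e-v\cdot\xi-\inf\si(H-v\cdot P)\le C|\la|<b^2/2 ,
\]
where $b$ is the uniform constant of Theorem~\ref{local}. Hence each point $(e,\xi)$ lies in an open half-space on whose $(H^\el,P^\el)$-spectral subspace Theorem~\ref{local} applies. Decompose the spectrum below $\Sigma$ into finitely many Borel pieces subordinate to these half-spaces. The direct sum of the resulting unitaries is $U_+$.

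Finally, complex conjugation in momentum space commutes with $H$ and $P$ and maps $x$ to $-x$. It converts these statements into the ones for $t\to-\infty$.
\end{proof}

\section{Inclusive collision cross-sections}\label{Cross}

We now work in the original frame, with $\la$ and $\Sigma$ as in Theorem~\ref{main}. Let $S\subset S_\Sigma$ be a compact set of electron momenta which is determined by velocities. By this we mean that $S$ contains every $\xi\in S_\Sigma$ with $\nabla E(\xi)\in\nabla E(S)$. This is automatic if $\nabla E$ is injective, as it is in the setting of \cite{Dy12}. Let $R_1,\dots,R_n\subset\real^3\setminus\{0\}$ be disjoint compact sets, and put
\[
\Delta=\{E(\xi)+|k_1|+\dots+|k_n|\ \,|\,\ \xi\in S,\ k_j\in R_j\},\qquad |\Delta|=\sup\Delta-\inf\Delta .
\]
Following \cite{Dy12}, let $C^+_S$ be the strong limit of $C^+(f)$ as $f$ tends pointwise and boundedly to $\one_{\nabla E(S)}$. Let $C^+_{R_j}$ be the limit of $C_g^+(\chi)$ as $g$ tends in the same way to $\one_{R_j}$, with supports staying away from zero.

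\begin{theorem}\label{projections}
These limits exist on all vectors of bounded energy in $\hil^+$. If $|\Delta|<|k|$ for all $k\in R_1\cup\dots\cup R_n$, then
\[
Q^+=\one_\Delta(H)\,C^+_{R_1}\cdots C^+_{R_n}C^+_S
\]
is an orthogonal projection on $\hil^+$. Its range consists of the states with $P^\el\in S$, exactly one outgoing photon in each $R_j$, and total energy in $\Delta$. In these states the remaining photons have total energy at most $|\Delta|$.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}(b) and Proposition~\ref{photon},
\[
C_S^+=\one_S(P^\el),\qquad C^+_{R_j}=\int_{R_j}dk\,a_+^*(k)a_+(k).
\]
These operators commute with each other and with $H=E(P^\el)+H^+_\ph$. In their joint spectral representation, $Q^+$ vanishes unless $H\in\Delta$, $P^\el\in S$, and every $R_j$ contains a photon. In that case, the electron together with one photon from each $R_j$ has energy at least $\inf\Delta$. The other photons therefore carry at most $|\Delta|$, and none of them lies in any $R_j$. So $Q^+$ takes only the values $0$ and $1$.
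\end{proof}

This completes the proof of Theorem~\ref{main}. Both $\hil^+$ and $\hil^-$ contain $\one(H<\Sigma)\hil$, so the scattering matrix $U_+U_-^*$ is unitary below $\Sigma$. If the incoming and outgoing sets $\Delta$ lie below $\Sigma$, the inclusive transition probabilities $(Q^-\Psi,Q^+Q^-\Psi)/\|Q^-\Psi\|^2$ of \cite{Dy12} are now defined for a charged electron.

\section{Conclusion and outlook}\label{Outlook}

We have shown that the detector approach and the cloud approach both give a complete description of low-energy Compton scattering in the massless Nelson model. One would like to have Theorem~\ref{main} for all form factors, all couplings and all $s<1/2$ at once. This is false, as we show in Appendix~\ref{D}.

\begin{proposition}\label{example}
For every $s>0$ there is a radial $\la\hat\rho\ge0$ in $C_0^\infty(\real^3)$ for which Theorem~\ref{main}(a) fails at $\Sigma=E_0+s$.
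\end{proposition}

The example is a neutral particle with a stable excited state. We do not know whether this can occur when $\hat\rho(0)\ne0$. At strong coupling, Theorem~\ref{local} covers a neighbourhood of every point of the mass shell which has a supporting plane of slope less than one. We have not proven that the asymptotic velocity exists on the remaining states below the Cherenkov threshold. We also do not treat energies above this threshold, where the field is expected to slow the electron down.

\appendix

\section{Proof of Proposition~\ref{spectral}}\label{A}

In a fiber, $H(\xi)=\frac12(\xi-\dGa(k))^2+Y_{(0,\infty)}-e_*$. A coherent trial state shows that $0\le e_*\le C\la^2$. On $\F_\si$ we define
\[
p_\si=\xi-\dGa(k),\qquad H_\si(\xi)=\tfrac12p_\si^2+Y_{[\si,\infty)}-e_*,\qquad E_\si(\xi)=\inf\si(H_\si(\xi)),
\]
and $m_\si=\inf_\xi E_\si(\xi)$, $d_\si=\sqrt{2(E_\si-m_\si)}$, $K_\si=H_\si(\xi)-E_\si(\xi)$. The value $\si=0$ gives the full model. Lemma~\ref{velocity}(a) holds for $H_\si-m_\si$, with the same proof.

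For $0\le\tau<\si\le1$ put $Y=Y_{[\tau,\si)}$ and $Q=\dGa(k\one(\tau\le\om<\si))$. Then
\begin{equation}\label{split}
H_\tau(\xi)=H_\si(\xi-Q)+Y .
\end{equation}
We have $\inf\si(Y)=0$. For $\tau>0$ this is a simple eigenvalue, with gap $\tau$. On the modes $\om<\si$ we have $\|\ka\|\le C\si$ and $\|\om^{-1/2}\ka\|^2\le C\si$. So the standard field bounds give
\begin{equation}\label{QY}
Q^2\le C\,\dGa(\om\one(\tau\le\om<\si))^2\le C(Y+\si)^2 ,
\end{equation}
and the same inequalities hold for the square roots. Product trial states in \eqref{split} give
\begin{equation}\label{trial}
E_\tau\le E_\si+C(d_\si\si+\si^2),\qquad -C\si^2\le m_\si\le0 .
\end{equation}
For $0\le z\le\min(d_\si(\xi),1/C)$ we have $H_\si(\xi-q)\ge m_\si+z^2/2-z|q|$. By \eqref{split} and \eqref{QY}, $E(\xi)\ge z^2/2-Cz\si-C\si^2$. Hence
\begin{equation}\label{dsigma}
d_\si(\xi)\le d(\xi)+C\si\quad\text{whenever the right side is small.}
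\end{equation}

\begin{proof}[Proof of Proposition~\ref{spectral}]
Let $\beta>0$ be a small constant, fixed below. Take $\si_0\le\beta$ so small that $d_\si(\xi)\le\beta$ for $d(\xi)\le\si_0$ and $\si\le\si_0$, and that Lemma~\ref{start} below applies at $\si_0$.

\emph{Comparison of scales.} Let $w(s)=\sqrt{1+s}-1$. This function is operator monotone and subadditive, and $w(s)\le\min(s/2,\sqrt s)$. Put
\[
A(q)=H_\si(\xi-q)-E_\si(\xi)+\beta|q|\ge0 .
\]
The identity $H_\si(\xi)=2H_\si(\xi-q)-H_\si(\xi-2q)+q^2$ gives $K_\si\le2A(q)+q^2$. Therefore $w(K_\si)\le A(Q)+w(Q^2)$. By \eqref{QY}, $w(Q^2)\le C(Y+\si^2)$. By \eqref{split} and \eqref{QY},
\[
0\le A(Q)+Y/2\le K_\tau+E_\tau-E_\si+C\beta\si .
\]
Together with \eqref{trial} this proves, for $0\le\tau<\si\le\si_0$,
\begin{equation}\label{compare}
w(K_\si)+Y\le C_1(K_\tau+\beta\si),\qquad |E_\tau-E_\si|\le C\beta\si ,
\end{equation}
where $C_1\ge1$. With $\tau=0$ and \eqref{QY} we obtain (a).

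\emph{The gap.} Let $c_1=1/(4C_1)$, $\theta\le c_1/3$ and $\beta\le c_1\theta$. We claim that for $\si=\si_j$ the operator $K_\si$ has a simple ground state $\psi_\si$ with gap at least $c_1\si$. For $j=0$ this follows from Lemma~\ref{start}, since $E_{\si_0}-m_{\si_0}\le C\si_0^2\le\si_0/4$.

Suppose that the claim holds for $\si$, and let $\tau=\theta\si$. The second min-max value of $w(K_\si)+Y$ is at least $\min(w(c_1\si),\tau)=\tau$. By \eqref{compare}, that of $K_\tau$ is at least $\tau/C_1-\beta\si\ge c_1\tau$. This proves the claim. Now \eqref{compare} with $\tau=0$ gives
\begin{equation}\label{Pi}
1-\Pi_\si\le C(K/\si+\beta),
\end{equation}
which is (b) when $\beta$ is small.

\emph{Proof of (c).} Let $V_\si=\ev{p_\si}_{\psi_\si}$. Let $\nu_\si$ be the least constant such that, for all unit vectors $n$,
\[
\pm n\cdot(p_\si-V_\si)\le\nu_\si\big(1+w(K_\si)/\si\big).
\]
It is finite because $p_\si^2\le2K_\si+C$. Let $\tau=\theta\si$. The block $\Pi_\si(p_\si-V_\si)\Pi_\si$ vanishes. On the range of $1-\Pi_\si$ the gap gives $1+w(K_\si)/\si\le C\theta(1+w(K_\si)/\tau)$. Hence
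\[
\pm n\cdot(p_\si-V_\si)\le C\theta^{1/2}\nu_\si\big(1+w(K_\si)/\tau\big).
\]
Since $p_\tau=p_\si-Q$ and $\beta\le\theta$, \eqref{compare} and \eqref{QY} give
\[
\pm n\cdot(p_\tau-V_\si)\le C(\theta^{1/2}\nu_\si+\si)(1+K_\tau/\tau).
\]
On $K_\tau\le1$ we have $K_\tau\le3w(K_\tau)$. Now conjugate $n\cdot(p_\tau-V_\si)$ with $(1+w(K_\tau)/\tau)^{-1/2}$. The blocks which involve $\one(K_\tau>1)$ are $O(\tau^{1/2})$, by $p_\tau^2\le2K_\tau+C$. Taking also the expectation in $\psi_\tau$, we find
\[
\nu_\tau+|V_\tau-V_\si|\le C\theta^{1/2}\nu_\si+C\si^{1/2},
\]
with $C$ independent of $\theta$. Fix $\theta$ so that $C\theta^{1/2}\le\theta^{1/3}/2$. Then $\nu_\si\le C_*\si^{1/3}$, and $V_{\si_j}$ has a limit $V$ with $|V-V_\si|\le C_*\si^{1/3}$. Using \eqref{compare} with $\tau=0$, we obtain the inequality in (c) with $V$ in place of $\nabla E$.

Insert this inequality into $H(\xi+q)=H(\xi)+q\cdot p+q^2/2$, with $\eps^{2/3}=C_*|q|$. This gives the lower bound in
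\begin{equation}\label{Taylor}
|E(\xi+q)-E(\xi)-q\cdot V|\le C_*|q|^{3/2}\qquad(|q|\text{ small}).
\end{equation}
The upper bound follows by testing on approximate ground states of $H(\xi)$. Thus $V=\nabla E(\xi)$, and $\nabla E$ is $\frac12$-H\"older.

\emph{Proof of (d).} Choose $L_0$ large and $\si=\si_j\in[\theta L_0\eps,L_0\eps]$. By \eqref{Pi}, $\|(1-\Pi_\si)\Phi\|^2\le1/4$. Let $Y=Y_{(0,\si)}$ and $\Pi=\Pi_\si\one(Y\le\eps/4)$. By \eqref{split}, \eqref{QY} and \eqref{compare},
\[
\Pi K\Pi=\Pi(E_\si-E-V_\si\cdot Q+Q^2/2+Y)\Pi\le\eps/4+C\beta\si\le\eps/2 ,
\]
provided $\beta$ is small compared with $1/L_0$. This is the last condition on $\beta$. Now
\[
\|\Pi\Phi\|^2\le\|K^{-1/2}\Phi\|\,\|K^{1/2}\Pi\Phi\|\le2^{-1/2}\|\Pi\Phi\| ,
\]
so $\|\Pi\Phi\|^2\le1/2$. Hence $\|\one(Y>\eps/4)\Phi\|^2\ge1/4$, which gives (d).

\emph{Proof of (e).} We have $\ev{H(\xi+q)}_\psi=E_\si(\xi)+q\cdot V_\si+q^2/2+O(\si)$. So the first bound follows from \eqref{compare} and \eqref{Taylor}, and from Lemma~\ref{velocity}(a) for large $q$. By the pull-through formula,
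\[
a(k)\psi=-\one(\om\ge\si)\,\ka(k)\,(H_\si(\xi-k)+\om-E_\si(\xi))^{-1}\psi .
\]
The resolvent is bounded by $2/\om$ and its $\om$-derivative by $C/\om^2$. Hence $\om\mapsto\om^{3/2}a(\om n)\psi$ has total variation at most $C|\log\si|$, and its Fourier transform is bounded by $C|\log\si|/|u|$.
\end{proof}

It remains to supply the start of the induction. The compactness argument in the next proof is close to that of \cite{HHS23}.

\begin{lemma}\label{start}
For all sufficiently small $\si>0$ and all $\xi$, the projection $\E=\one(H_\si(\xi)\le m_\si+\si/2)$ has rank at most one. The same holds for any given $\si\le1$ if $C\la^2<\si/2$.
\end{lemma}

\begin{proof}
The second min-max value of $H_\si(\xi)$ is at least $\si-e_*$. This proves the second claim.

Suppose that the first claim fails along $\si_l\to0$ and $\xi_l$. Since $|\dGa(k)|\le C(Y_{[\si,\infty)}+1)$ on $\F_\si$, the $\xi_l$ are bounded, and we may assume $\xi_l\to\xi$. We drop the index $l$ for the moment. Let $\psi=\E\psi$ be a unit vector, let $\om\ge\si$, and put
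\[
A=H_\si(\xi-k)-m_\si+\om\ge\om,\qquad A'=H_\si(\xi)-m_\si .
\]
The derivation of \eqref{pull}, applied to $a+\gamma$, gives
\[
(a(k)+\gamma(k))\psi=\gamma(k)\int_0^\infty ds\,\e^{-sA}(k^2/2-k\cdot p_\si)\e^{sA'}\psi .
\]
By Lemma~\ref{velocity}(a), $\pm n\cdot p_\si\le\om^{-1/2}(A'+\om)$ for unit vectors $n$. On the support of $\ka$ we also have $A'+\om\le CA$. Hence $\|A^{-1/2}p_\si\E\|\le C$. Since $\int_0^\infty ds\,\|\e^{-sA}A^{1/2}\|\e^{s\om/2}\le C\om^{-1/2}$, we get
\begin{equation}\label{dominated}
\|(a(k)+\gamma(k))\psi\|\le C|\ka(k)|\,\om^{-1/2}\in L^2(\real^3).
\end{equation}
By \eqref{pull}, these functions of $k$ are also equicontinuous on compact subsets of $\real^3\setminus\{0\}$.

Apply the Weyl operator which turns $a+\gamma$ into $a$ on $\F_\si$, and put the vacuum in the modes $\om<\si$. The resulting vectors $\tilde\psi$ are precompact in $\F$. Indeed, their photon number is bounded in expectation, and $\ev{\dGa(1-\varpi)}=\|(1-\varpi)a\tilde\psi\|^2$ is uniformly small for a suitable finite-rank projection $\varpi$. Passing to a subsequence, we obtain two orthonormal limit vectors. By \eqref{dominated} they lie in $\Gamma(L^2(\{\ka\ne0\}))$.

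The Wiener--It\^o isomorphism identifies this space with $L^2$ of the Poisson process $\mathcal N$ of intensity $\gamma^2dk$ \cite[Chapter 18]{LP17}. Under it $a(k)$ becomes $-\gamma(k)D_k$, where $D_kG(\mathcal N)=G(\mathcal N+\de_k)-G(\mathcal N)$. By the Mecke formula, the form of the transformed $H_\si(\xi)$ becomes
\[
\mathfrak q_\si(G)=\mathbb E\Big[\Big(\tfrac12\Big|\xi-\int_{\om\ge\si}k\,d\mathcal N\Big|^2-e_*\Big)|G|^2+\int dk\,\om\gamma^2|D_kG|^2\Big],
\]
where $G$ depends only on the points with $\om\ge\si$. The form $\mathfrak q_0$ is well defined, and its potential is integrable, because $\int(|k|+k^2)\gamma^2<\infty$. Conditioning on the points with $\om<\si$ gives $\mathfrak q_0\ge m_\si$ for every $\si$, so $\mathfrak q_0\ge0$. By Fatou's lemma both limit vectors lie in the kernel of $\mathfrak q_0$.

This kernel has dimension at most one, by the Perron--Frobenius argument. It is invariant under conjugation and under $G\mapsto|G|$. So it suffices to show that a non-zero $G\ge0$ in it is positive almost surely. Test the equation for $G$ against $G_\eps=(1-G/\eps)_+$, which is in the form domain. Since $0\le GG_\eps\le\eps$,
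\[
\mathbb E\int dk\,\om\gamma^2\,D_kG\,D_kG_\eps\to0\quad\text{as }\eps\to0 .
\]
The integrand is non-positive, so Fatou's lemma gives $D_k\one(G=0)=0$ almost everywhere. Thus $\one(G=0)$ is a multiple of the vacuum, that is, a constant, and hence zero. This contradicts the existence of two orthonormal vectors in the kernel.
\end{proof}

\section{Proof of Proposition~\ref{radiation}}\label{B}

\begin{proof}[Proof of (a)]
Let $t=s'-s$ and $B=|g|^2(H)\e^{itH}$. By \eqref{field}, $(\dot U_s,\dot U_{s'})$ is a matrix element of
\[
\int dk\,\om\ka^2m(\om/\si)^2\e^{it\om}\,\e^{ikx}B\,\e^{-ikx}.
\]
This operator arises by multiplying the $x$-kernel of $B$ by $\mathcal G(x-x')$, where
\[
\mathcal G(z)=\la^2\int\frac{dn}{2|n|}\int_0^\infty d\om\,\om^2\hat\rho(\om n)^2m(\om/\si)^2\e^{i\om(t+n\cdot z)} .
\]
The map $B\mapsto\mathcal GB$ has norm at most $\|\hat{\mathcal G}\|_1\le C\la^2\si^3$. This suffices when $\si|t|\le1$.

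Otherwise choose $b'<b''<c_0$ such that $g$ is supported below $b'^2/2$. By Lemma~\ref{velocity}(b), up to an error $C\la^2\si^3|t|^{-3}$, we may replace $B$ by an operator of range $b'|t|$. We may then multiply $\mathcal G$ by a smooth function of $z/t$ which is supported in $|z|\le b''|t|$ and equals one near $|z|\le b'|t|$. In this region, integration by parts in $\om$ gives $|\partial^\alpha\mathcal G|\le C_\alpha\la^2|t|^{-3-|\alpha|}$. Hence the Fourier transform of the truncated function has $L^1$ norm at most $C\la^2|t|^{-3}$.
\end{proof}

\begin{proof}[Proof of (b)]
The kernel $\re(\dot U_s,\dot U_{s'})$ is symmetric. So the difference to be estimated equals
\begin{equation}\label{IMS}
-\tfrac12\iint ds\,ds'\,(\vartheta_1(s)-\vartheta_1(s'))(\vartheta_2(s)-\vartheta_2(s'))\,\re(\dot U_s,\dot U_{s'}).
\end{equation}
By (a), it is bounded by $C\int dt\,|t|\min(1,|t|/\ell)\min(\si,1/|t|)^3\le C\ell^{-1}\log(2+\si\ell)$.
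\end{proof}

\begin{proof}[Proof of (c)]
\emph{Upper bound at one energy scale.} Let $\eps\le2b^2$ and $\ell\ge1/\eps$, and let $\Phi\in\hil_{2b}$ be a unit vector with $K\le6\eps$. The operator $F_t^\ell(k)$ changes $P$ by $-k$, and it changes $H$ by $-\om$ up to $1/\ell$. By Lemma~\ref{velocity}(a), $K\le7\eps-\om/2$ on $F^\ell_t(k)\Phi$. So this vector vanishes for $\om>14\eps$, and
\[
F_t^\ell\Phi=\int ds\,\zeta(s)U_{t+\ell s},
\]
where $U$ is defined with $\si=14\eps$. Proposition~\ref{spectral}(a) gives $\|U_s\|^2\le C\eps$, and hence
\begin{equation}\label{oneupper}
\|F_t^\ell\Phi\|^2\le C\eps .
\end{equation}
For the indicator function of an interval $J$, the expression \eqref{IMS} is $O(\si)$. Therefore
\begin{equation}\label{power}
\Big|\int_J\pi\Big|\le C\eps\quad\text{for all intervals }J .
\end{equation}

\emph{Lower bound at one energy scale.} Suppose in addition that $\eps\le K\le4\eps$ on $\Phi$. Let $\ell=L/\eps$ and $\om\le L_0\eps$. Apply Lemma~\ref{exponential} with $\E=\one(H\le b)$ and $V=0$. Here $\nu,\eta\le C\sqrt b$, by Lemma~\ref{velocity}(a) and Chebyshev's inequality. We obtain
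\[
\|(\e^{-ikx(s)}-\e^{-ikx})\Phi\|\le C\sqrt b\,(1+|k||s|).
\]
Inserting this in \eqref{field}, we find on $\om\le L_0\eps$
\[
F_0^\ell\Phi=\om^{1/2}(a+\gamma\e^{-ikx})\Phi-\om^{1/2}\gamma\,\hat\zeta(\ell\om)\e^{-ikx}\Phi+O(L^2\sqrt{b\eps}),
\]
where $\hat\zeta(0)=1$ and the error is in $L^2(dk;\hil)$. By Proposition~\ref{spectral}(d) the first term has norm at least $\sqrt\eps/4$. The second has norm at most $C\sqrt{\eps/L}$. So $\|F^\ell_t\Phi\|\ge\sqrt\eps/5$ if $L$ is large and then $b$ is small. This holds for every $t$, by covariance.

Now let $R\ge\ell$. Then
\[
F^\ell_t\Phi-F^R_t\Phi=\int ds\,\vartheta(s-t)\dot U_s,\qquad \vartheta(s)=\Theta(s/R)-\Theta(s/\ell),\qquad \|\vartheta\|_2^2\le CR .
\]
The function $|I|^{-1}\one_I*\vartheta^2$ has total variation at most $CR/|I|\le C/L$. By (b) and \eqref{power},
\[
\frac1{|I|}\int_Idt\,\|F^\ell_t\Phi-F^R_t\Phi\|^2\le C\eps\,\frac{\log L}{L}.
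\]
For large $L$ it follows that
\begin{equation}\label{onelower}
\frac1{|I|}\int_Idt\,\|F_t^R\Phi\|^2\ge\eps/36 .
\end{equation}

\emph{Summation over scales.} Let $B$ be the compression to $\hil_{2b}$ of $(F^R_t)^*F_t^R$, or of its average over $I$. It commutes with $P$ and changes $H$, hence also $K$, by at most $2/R$. Take a smooth dyadic partition $1=\chi_0^2+\sum_\eps\chi_\eps^2$ by functions of $K$. Here $L/R\le\eps\le2b^2$, the function $\chi_\eps$ is supported in $[\eps,4\eps]$, and $\chi_0$ is supported in $K\le4L/R$.

In $\chi_\eps[\chi_\eps,B]$ we may replace $B$ by its compression $B_\eps$ to $K\le6\eps$. By \eqref{oneupper}, $\|B_\eps\|\le C\eps$. Bernstein's inequality for $s\mapsto\e^{isK}B_\eps\e^{-isK}$ gives
\[
\|[\chi_\eps,B_\eps]\|\le C\eps^{-1}\|[K,B_\eps]\|\le C/R .
\]
The terms containing $\chi_0$ are $O(1/R)$ by \eqref{oneupper}. Hence $B=\sum_\eps\chi_\eps B\chi_\eps+O(R^{-1}\log R)$. Now \eqref{oneupper} and \eqref{onelower} give the two inequalities.
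\end{proof}

\section{Proof of Lemma~\ref{reset}}\label{C}

\begin{proof}
In $\V_{1/R}\otimes\F_{1/R}$, the photons of $\Psi$ have energies at least $1/R$, and $j_0$ raises each of these by at most $1/R$. So the energy in the first factor at most doubles, and $\Phi\in\hil_{2b}\otimes\F$.

Put $G^s=\e^{is\om}G_x$. Up to unitary factors on both sides, $\frac{d}{ds}\U_s$ equals
\[
\big(\phi(qG^s)\otimes1-1\otimes\phi(j_1G^s)\big)\check\Gamma .
\]
Both $qG^s$ and $j_1G^s$ lie in $\mfh_{1/R}$ and have norm at most $\sqrt2\,\|q^{1/2}G^s\|$. For $s\ge t_2$ and $|x|\le4bs$, the function $\chi G^s$ is concentrated within $O(R)$ of $u=s-n\cdot x\ge s/\Lambda$, with rapidly decaying tails. Since $t_1\le s/\Lambda^2$ and $R\le s^{1-\de}$, we get $\|q^{1/2}G^s\|\le C_Ns^{-N}$ in this region.

Call a vector $\Xi\in\hil_{3b}$ \emph{localized after $s$} if
\[
\|\one(|x|>4br)\e^{-irH}\Xi\|\le C_Nr^{-N}\quad\text{for }r\ge s .
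\]
On $\hil_{3b}$ the number operator of $\mfh_{1/R}$ is bounded by $CR$. The Cauchy--Schwarz inequality therefore handles the region $|x|>4br$. For $\Xi$ localized after $s\ge t_2$ we obtain
\begin{equation}\label{Cook}
\|(\U_{s'}-\U_s)\Xi\|\le C_Ns^{-N},\qquad s'\ge s .
\end{equation}

Next we identify the limit. By \eqref{field} and the same estimates, $q^{1/2}a_s\Xi$ converges in norm for localized $\Xi$. Such vectors are dense in $\hil_{3b}$ by Lemma~\ref{velocity}(b). So $q^{1/2}a_s\Xi\to q^{1/2}a_+\Xi$ for all $\Xi\in\hil_{3b}$. If moreover $\Xi\in\V_{1/R}$, then $1-\Gamma(j_0)\le\dGa(q)$ gives
\[
\|\U_s\Xi-\Xi\otimes\Omega\|^2\le2\|q^{1/2}a_s\Xi\|^2\to0 .
\]
Since $\U_sW_s(h)=(W_s(j_0h)\otimes W(j_1h))\U_s$, it follows that $\U_s\to\U$ on the vectors $W_+(h)\Xi$ with $h\in\mfh_{1/R}$ and $\Xi\in\V_{1/R}\cap\hil_{3b}$. Their closed span contains $\hil_{3b}$. Thus we may replace $\U_{s'}$ by $\U$ in \eqref{Cook}. Taking $\Xi=\Psi$ gives the first estimate of the lemma.

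For the second, choose $g\in C_0^\infty((-\infty,2b^2))$ equal to one on $[0,b^2/2]$, and put $\Xi=g(H)\e^{-ikx(s)}\Psi$. By \eqref{A1} and Lemma~\ref{velocity}(b), $\Xi$ is localized after $s$. It differs by at most $C_*|k|$ from both $\e^{-ikx(s)}\Psi$ and $\one_{3b}\e^{-ikx(s)}\Psi$. The claim follows from \eqref{Cook} and $\U_s\e^{-ikx(s)}=\e^{-ikx(s)}\U_s$.
\end{proof}

\section{Proof of Proposition~\ref{example}}\label{D}

\begin{proof}
We use the Hamiltonian \eqref{H}, without an additive constant. Fix $0<\si<\min(s/2,1/10)$ and put $e=\si+\si^2/2$. Let $\ka\ge0$ be smooth, radial and supported in $D=\{\si\le|k|\le\si+\eps^3\}$, with $\|\ka\|=\eps$ small. The subspace $\hil_D$ of states with no photons outside $D$ reduces $(H,P)$. With the Legendre polynomials $P_l$ we define
\[
I_l=\frac12\int_{-1}^1dz\,\frac{P_l(z)}{e+\si^2z}.
\]
By Rodrigues' formula $I_2>0$.

For $|\xi|\le3\si$ the restricted fiber Hamiltonian has an isolated simple ground state, with a gap which is uniform in $\eps$. Its energy is $E(\xi)$, because by Lemma~\ref{velocity}(a) free photons outside $D$ cannot lower it. Second-order perturbation theory gives
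\[
e_1:=\min_{k\in D}\big(E(-k)+|k|\big)=e-I_0\eps^2+O(\eps^3).
\]
On $\hil_D$ all asymptotic photons lie in $D$. Suppose that Theorem~\ref{main}(a) holds at $\Sigma=E_0+s$. Then, by Lemma~\ref{velocity}(a) and the continuity of the fibers in $\xi$, the restriction of $H(0)$ has no spectrum in $(E(0),e_1)$.

Let $\mathcal Y$ be a spherical harmonic of degree two with mean square one, and put $\psi_1=\eps^{-1}a^*(\ka\mathcal Y)\Omega$. Let $A$ be the free fiber Hamiltonian at $\xi=0$ minus $e$. On the two-photon space it equals $e+k\cdot k'+O(\eps^3)$. For $\psi=\psi_1-A^{-1}a^*(\ka)\psi_1$, the Funk--Hecke formula gives
\[
\ev{H(0)-e}_\psi=-\ev{A^{-1}}_{a^*(\ka)\psi_1}+O(\eps^3)=-(I_0+I_2)\eps^2+O(\eps^3).
\]
The vector $\psi$ has angular momentum two, so it is orthogonal to the ground state. Its energy is below $e_1$ for small $\eps$. This is a contradiction.
\end{proof}

\end{document}
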